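# Gowers's bound for product-free sets is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gowers proved that a product-free subset of a finite group has density at most $\delta^{-1/3}$, where $\delta$ is the least degree of a non-trivial representation. For $G=\mathrm{PSL}_2(q)$ this bounds the size of a product-free set by $O(|G|^{8/9})$, while the best known construction, due to Kedlaya, has size of order $|G|^{5/6}$. We show that Gowers's bound is sharp up to a constant factor. We construct explicit symmetric product-free sets of size at least $\frac17|G|^{8/9}$ in $\mathrm{SL}_2(q)$ for every odd cube $q$, and in $\mathrm{PSL}_2(q)$ for every cube $q\equiv1\pmod 4$. We also determine the order of magnitude of the largest product-free subset of $\mathrm{Sp}_6(r)$ for every odd $r$. The construction uses half of a conic and the external points of a conic.

## 1. Introduction

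A subset $A$ of a group is *product-free* if $xy=z$ has no solution with $x,y,z\in A$, not necessarily distinct. It is *symmetric* if $A=A^{-1}$. For a non-trivial finite group $G$, write

- $\alpha(G)$ for the largest size of a product-free subset, and $\beta(G)=\alpha(G)/|G|$;
- $\delta(G)$ for the least degree of a non-trivial complex representation;
- $m(G)$ for the least index of a proper subgroup.

### Previous results

The problem of estimating $\alpha(G)$ was raised in 1985 by Babai and Sós [2], who observed that $\beta(G)\ge 1/m(G)$. Kedlaya [6] improved this to $\beta(G)\ge c\,m(G)^{-1/2}$, with $c>0$ absolute. The general upper bound is due to Gowers.

**Theorem G** (Gowers [4, Theorem 3.3]). *If $A,B,C\subseteq G$ and $AB\cap C=\emptyset$, then $|A||B||C|\le |G|^3/\delta(G)$. In particular, $\beta(G)\le\delta(G)^{-1/3}$.*

Gowers's main example is $G=\mathrm{PSL}_2(q)$. For this group, and for $\mathrm{SL}_2(q)$, the two results give
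$$c\,|G|^{5/6}\le\alpha(G)\le 2|G|^{8/9}.\tag{1}$$

Kedlaya [7, §6] raised the problem of closing this gap. He showed that Theorem G is sharp for three sets of very unequal sizes, and wrote that he had "no idea" whether it can be sharpened when $A=B=C$, or even when $A=B$.

Eberhard [3] showed that $\delta^{-1/3}$ is the right threshold for two-sided product mixing. However, his examples have too many solutions of $xy=z$, rather than none. For alternating groups he proved that $\beta$ has order $\delta^{-1/2}$ up to logarithmic factors. Keevash, Lifshitz and Minzer [8] then determined the largest product-free subsets of all large alternating groups. In that family, Kedlaya's exponent is the correct one.

To my knowledge, neither exponent in (1) has been improved for any infinite set of $q$, and no family of groups with $\delta\to\infty$ was known to have product-free sets of density comparable to $\delta^{-1/3}$.

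### New results

**Theorem 1.** *Let $r$ be an odd prime power and $q=r^3$. Then $\mathrm{SL}_2(q)$ contains a symmetric product-free set of size*
$$\tfrac14\,r^5(r-1)^2(r+1).$$
*If $r\equiv1\pmod4$, its image in $\mathrm{PSL}_2(q)$ is product-free and has the same density. Consequently, if $G=\mathrm{SL}_2(q)$, or if $G=\mathrm{PSL}_2(q)$ with $r\equiv 1\pmod 4$, then*
$$\tfrac17\,|G|^{8/9}\le\alpha(G)\le2\,|G|^{8/9}.$$

The second family requires no subfield.

**Theorem 2.** *Let $r$ be an odd prime power. Then $\mathrm{Sp}_6(r)$ contains a symmetric product-free set of size*
$$\tfrac14\,r^{15}(r-1)^3(r^2-1).$$
*If $r\equiv1\pmod4$, its image in $\mathrm{PSp}_6(r)$ is product-free and has the same density. For these groups, $\beta(G)=\Theta(1/r)$.*

For comparison, Kedlaya's bound gives density of order $r^{-5/2}$ in $\mathrm{Sp}_6(r)$.

**Corollary 3.** *Every group $G$ in Theorems 1 and 2 satisfies*
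$$\tfrac1{20}\,\delta(G)^{-1/3}\le\beta(G)\le\delta(G)^{-1/3}.$$
*The lower bound is witnessed by a symmetric set $A$ with $1\notin A^3$.*

Since $\delta(G)\to\infty$ in these families, this answers Kedlaya's question. Theorem G cannot be improved by more than a constant factor, even when $G$ is simple and $A=B=C=A^{-1}$. The same is true of the "Gowers trick" of Nikolov and Pyber [12, Corollary 1], which says that $|A|>|G|\,\delta(G)^{-1/3}$ implies $A^3=G$.

Apart from Theorem G and elementary facts about finite fields, the proofs use only the classical bounds [9]
$$\delta(\mathrm{SL}_2(r^3))\ge\frac{r^3-1}2,\qquad \delta(\mathrm{Sp}_6(r))\ge\frac{r^3-1}{2}\qquad(r\text{ odd}).\tag{2}$$
These also hold for the simple quotients. Neither Theorem G nor (2) is needed for the constructions.

### The method

Similar geometry appears in the work of Montinaro, Zhao, Zhang and Zhou [10]. They settle a problem on $\mathrm{PSL}_2(q)$-invariant designs by moving it to a plane containing the conic $X_0X_2=X_1^2$. There the diagonal subgroup preserves the bitangent conics $X_0X_2=hX_1^2$. The quadratic character both cuts these conics into halves and separates internal from external points.

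The same conic appears here, but in the plane over the subfield $\mathbb F_r$, which we reach by the trace. To a matrix we attach two points. We require the first to lie on a half-conic and the second to be external to a conic. The first condition costs a factor of about $2r$ in density, and the second a factor of about $2$. A relation $g_1g_2=g_3$ among three such matrices then produces a non-degenerate ternary quadratic form whose determinant lies in two different square classes.

Two debts should be recorded. The identity in Lemma 7 is the classical composition law for generating functions of symplectic maps. It underlies the Weil representation [13] and the Maslov index; see [11] for the latter in finite geometry. The use of a two-colouring to exclude degenerate triangles is in the spirit of Alon's triangle-free graphs [1].

## 2. Two determinants and a count

Throughout, $r$ is an odd prime power, $q=r^3$, $K=\mathbb F_r$ and $F=\mathbb F_q$. The trace and norm from $F$ to $K$ are
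$$\operatorname{Tr}(u)=u+u^r+u^{r^2},\qquad \operatorname N(u)=u^{1+r+r^2}.$$

Let $\chi$ be the quadratic character of $F$, with $\chi(0)=0$. Since $(q-1)/(r-1)=1+r+r^2$ is odd, $\chi$ restricts to the quadratic character of $K$, and
$$\chi(\operatorname N(u))=\chi(u)\qquad(u\in F).$$

The *determinant* of a quadratic form $v\mapsto v^{T}Bv$, with $B$ symmetric, is $\det B$. A linear substitution with square matrix $L$ multiplies it by $(\det L)^2$.

**Lemma 4.** *Let $s_1,s_2,s_3\in K^*$, and let $t_1,t_2,t_3\in K^*$ be non-squares. Then the form*
$$\Phi(x,y,z)=s_1(x-t_1y)^2+s_2(y-t_2z)^2-s_3(x-t_3z)^2$$
*is non-degenerate, and $\chi(\det\Phi)=\chi(-s_1)\chi(-s_2)\chi(-s_3)$.*

*Proof.* We have
$$\det\begin{pmatrix}1&-t_1&0\\0&1&-t_2\\1&0&-t_3\end{pmatrix}=t_1t_2-t_3.$$
This is non-zero, because $t_1t_2$ is a square and $t_3$ is not. The claim follows from $\det\Phi=-s_1s_2s_3(t_1t_2-t_3)^2$. ∎

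**Lemma 5.** *Let $\kappa\in F^*$ and $e_1,e_2,e_3\in F$. Consider the quadratic form on $K^3$ given by*
$$\Psi(x,y,z)=\operatorname{Tr}\big(\kappa(e_1x+e_2y+e_3z)^2\big).$$
*If $\Psi$ is non-degenerate, then $\chi(\det\Psi)=\chi(\kappa)$.*

*Proof.* Let $E$ be the $3\times3$ matrix whose $i$th row is $(e_i,e_i^r,e_i^{r^2})$. The matrix of $\Psi$ is
$$\big(\operatorname{Tr}(\kappa e_ie_j)\big)_{i,j}=E\,\operatorname{diag}(\kappa,\kappa^r,\kappa^{r^2})\,E^T.$$
Hence $\det\Psi=\operatorname N(\kappa)(\det E)^2$. If this is non-zero, its quadratic character is $\chi(\operatorname N(\kappa))=\chi(\kappa)$. ∎

Let $\mathcal C$ be the conic $X_0X_2=X_1^2$ in $\mathrm{PG}(2,r)$. A point is *external* to $\mathcal C$, that is, lies on two tangents, exactly when $X_1^2-X_0X_2$ is a non-zero square. The next lemma amounts to counting external points.

**Lemma 6.** *The set*
$$\mathcal E=\{u\in F^*:\chi(-u\operatorname{Tr}(u))=1\}$$
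*has $\frac12r(r^2-1)$ elements, and $\mathcal E=-\mathcal E$.*

*Proof.* The second assertion is immediate.

The homomorphism $K^*\times F^*\to F^*$, $(\lambda,v)\mapsto\lambda v^2$, is onto, because $K^*$ contains a non-square of $F$. Its fibres therefore have size $r-1$. For $u=\lambda v^2$ we have
$$\chi(-u\operatorname{Tr}(u))=\chi\big(-\lambda^2v^2\operatorname{Tr}(v^2)\big)=\chi\big(-\operatorname{Tr}(v^2)\big).$$
So $|\mathcal E|$ equals the number of $v\in F$ for which $-\operatorname{Tr}(v^2)$ is a non-zero square.

The ternary form $\operatorname{Tr}(v^2)$ over $K$ is non-degenerate, since $F/K$ is separable. By Lemma 5 its determinant is a square. Non-degenerate quadratic forms over $K$ are classified by their dimension and the square class of their determinant. Hence, in suitable coordinates,
$$\operatorname{Tr}(v^2)=X_0X_2-X_1^2,$$
as the right side has determinant $1/4$.

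Fix a non-zero square $w\in K$ and count the solutions of $X_1^2-X_0X_2=w$. The two values of $X_1$ with $X_1^2=w$ give $2r-1$ solutions each. The other $r-2$ values give $r-1$ each. The total is $r^2+r$. There are $(r-1)/2$ choices of $w$, which gives the result. ∎

## 3. The construction in $\mathrm{SL}_2(q)$

Write elements of $\mathrm{SL}_2(F)$ as $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}$.

**Definition.** Let $A$ be the set of $g\in\mathrm{SL}_2(F)$ with $c\ne0$ that satisfy the following two conditions.

**(A1)** There are $s\in K^*$ and a non-square $t\in K^*$ such that
$$\big(\operatorname{Tr}(a/c),\ \operatorname{Tr}(1/c),\ \operatorname{Tr}(d/c)\big)=s\,(1,t,t^2).$$

**(A2)** $1/c\in\mathcal E$.

Condition (A1) says that the three traces are the coordinates of a point on the half $\{(1:t:t^2):\chi(t)=-1\}$ of $\mathcal C$. By the proof of Lemma 6, condition (A2) says that $1/c=\lambda v^2$, where $\lambda\in K^*$ and the point $Kv$ is external to the conic $\operatorname{Tr}(v^2)=0$.

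For $g\in A$, the elements $s$ and $t$ are uniquely determined. Condition (A2) reads $\chi(-st/c)=1$. Since $\chi(t)=-1$, we get
$$\chi(-s)=-\chi(c).\tag{3}$$

### 3.1. The set $A$ is product-free

For $g\in \mathrm{SL}_2(F)$ with $c\ne0$, put
$$f_g(x,y)=\frac{ax^2-2xy+dy^2}{c}.$$
If $g\in A$, then (A1) gives
$$\operatorname{Tr}f_g(x,y)=s(x-ty)^2\qquad(x,y\in K).\tag{4}$$

**Lemma 7.** *Let $g_i=\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}\in\mathrm{SL}_2(F)$ satisfy $g_1g_2=g_3$ and $c_1c_2c_3\neq0$. Then*
$$f_{g_1}(x,y)+f_{g_2}(y,z)-f_{g_3}(x,z)=\frac{(c_2x-c_3y+c_1z)^2}{c_1c_2c_3}.$$

*Proof.* The lower-left entries of $g_3=g_1g_2$, $g_2=g_1^{-1}g_3$ and $g_1=g_3g_2^{-1}$ give
$$c_3=c_1a_2+d_1c_2,\qquad c_2=a_1c_3-c_1a_3,\qquad c_1=c_3d_2-d_3c_2.$$
So the coefficients of $x^2$, $y^2$, $z^2$ on the left side are
$$\frac{a_1}{c_1}-\frac{a_3}{c_3}=\frac{c_2}{c_1c_3},\qquad
\frac{d_1}{c_1}+\frac{a_2}{c_2}=\frac{c_3}{c_1c_2},\qquad
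\frac{d_2}{c_2}-\frac{d_3}{c_3}=\frac{c_1}{c_2c_3}.$$
The coefficients of $xy$, $yz$, $xz$ are $-2/c_1$, $-2/c_2$, $2/c_3$. All six agree with the right side. ∎

Suppose now that $g_1,g_2,g_3\in A$ and $g_1g_2=g_3$. Let $s_i,t_i$ be the parameters of $g_i$ in (A1). Take $x,y,z\in K$ in Lemma 7 and apply the trace. By (4), we obtain an equality of quadratic forms on $K^3$:
$$s_1(x-t_1y)^2+s_2(y-t_2z)^2-s_3(x-t_3z)^2
=\operatorname{Tr}\left(\frac{(c_2x-c_3y+c_1z)^2}{c_1c_2c_3}\right).$$

Call this form $\Phi$. By Lemma 4 and (3), it is non-degenerate and
$$\chi(\det\Phi)=\prod_{i=1}^3\chi(-s_i)=-\chi(c_1c_2c_3).$$
By Lemma 5, applied to the right side with $\kappa=1/(c_1c_2c_3)$,
$$\chi(\det\Phi)=\chi(c_1c_2c_3).$$
Since $c_1c_2c_3\ne0$, this is a contradiction. Hence $A$ is product-free.

### 3.2. The size of $A$

The map $g\mapsto(a/c,\,1/c,\,d/c)$ is a bijection from $\{g\in\mathrm{SL}_2(F):c\neq0\}$ to $F\times F^*\times F$, because $b=(ad-1)/c$. An element of $A$ is therefore obtained exactly once by the following choices.

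1. Choose $1/c\in\mathcal E$. By Lemma 6 there are $r(r^2-1)/2$ choices, and each has $\operatorname{Tr}(1/c)\ne0$.
2. Choose a non-square $t\in K^*$. There are $(r-1)/2$ choices, and each determines $s=\operatorname{Tr}(1/c)/t\neq0$.
3. Choose $a/c$ of trace $s$ and $d/c$ of trace $st^2$. There are $r^2$ choices for each.

Thus
$$|A|=\frac{r(r^2-1)}2\cdot\frac{r-1}2\cdot r^4=\frac{r^5(r-1)^2(r+1)}4.$$

### 3.3. Symmetry and passage to $\mathrm{PSL}_2(q)$

Let $g\in A$. Both $g^{-1}=\begin{pmatrix}d&-b\\-c&a\end{pmatrix}$ and $-g$ have lower-left entry $-c$. Since $\mathcal E=-\mathcal E$, both satisfy (A2).

The triple of traces of $g^{-1}$ is $-st^2\,(1,t^{-1},t^{-2})$. As $t^{-1}$ is a non-square, $A=A^{-1}$.

The triple of traces of $-g$ is $s\,(1,-t,t^2)$. If $r\equiv1\pmod4$, then $-t$ is a non-square, so $A=-A$. In that case $A$ is the full preimage of its image $\bar A$ in $\mathrm{PSL}_2(q)$. Hence $\bar A$ is symmetric and product-free, and $|\bar A|=|A|/2$.

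### 3.4. Completion of the proof of Theorem 1

We have $|A|=\frac14r^8(1-r^{-1})(1-r^{-2})$.

If $G=\mathrm{SL}_2(q)$, then $|G|<r^9$ and $r\ge3$, so
$$|A|\ge\tfrac4{27}r^8>\tfrac17|G|^{8/9}.$$

If $G=\mathrm{PSL}_2(q)$ with $r\equiv1\pmod4$, then $2|G|<r^9$ and $r\ge5$, so
$$|\bar A|\ge\tfrac{12}{125}r^8>\tfrac{12}{125}\,2^{8/9}|G|^{8/9}>\tfrac17|G|^{8/9}.$$

In both cases (2) gives $\delta(G)\ge(q-1)/2>|G|^{1/3}/8$. Theorem G then gives $\alpha(G)\le2|G|^{8/9}$. ∎

## 4. The construction in $\mathrm{Sp}_6(r)$

Write $g\in\mathrm{Sp}_6(K)$ as $\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with $3\times3$ blocks, relative to the standard symplectic form. Then
$$g^{-1}=\begin{pmatrix}d^T&-b^T\\-c^T&a^T\end{pmatrix}.$$
In particular, $a^Tc$ and $cd^T$ are symmetric, and $a^Td-c^Tb=I$.

Suppose that $c$ is invertible. Then
$$S=ac^{-1},\qquad R=c^{-1}d$$
are symmetric, and $g$ is determined by $(S,c,R)$. Conversely, every triple with $S,R$ symmetric and $c$ invertible arises, namely from the symplectic matrix
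$$\begin{pmatrix}I&S\\0&I\end{pmatrix}\begin{pmatrix}0&-c^{-T}\\c&0\end{pmatrix}\begin{pmatrix}I&R\\0&I\end{pmatrix},$$
where $c^{-T}=(c^{-1})^T$.

**Definition.** Let $B$ be the set of $g\in\mathrm{Sp}_6(K)$ with $c$ invertible that satisfy the following two conditions.

**(B1)** $\big(S_{11},\,(c^{-1})_{11},\,R_{11}\big)=s\,(1,t,t^2)$ for some $s\in K^*$ and some non-square $t\in K^*$.

**(B2)** $\chi\big(-(c^{-1})_{11}\det c\big)=1$.

As in (3), every $g\in B$ satisfies
$$\chi(-s)=-\chi(\det c).\tag{5}$$

For $g$ with $c$ invertible and column vectors $X,Y\in K^3$, put
$$f_g(X,Y)=X^TSX-2Y^Tc^{-1}X+Y^TRY.$$

**Lemma 8.** *Suppose that $g_1g_2=g_3$ in $\mathrm{Sp}_6(K)$ and that $c_1,c_2,c_3$ are invertible. Then $M=c_1^{-1}c_3c_2^{-1}$ is symmetric, and*
$$f_{g_1}(X,Y)+f_{g_2}(Y,Z)-f_{g_3}(X,Z)=W^TM^{-1}W,$$
*where $W=MY-c_1^{-1}X-c_2^{-T}Z$.*

*Proof.* Comparing lower-left blocks as in Lemma 7 gives
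$$c_3=c_1a_2+d_1c_2,\qquad c_2=a_1^Tc_3-c_1^Ta_3,\qquad c_1=c_3d_2^T-d_3c_2^T.$$
The first equation says that $M=R_1+S_2$, which is symmetric. Using $M^{-1}=c_2c_3^{-1}c_1$ and the other two equations, we get
$$\begin{aligned}
c_1^{-T}M^{-1}c_1^{-1}&=c_1^{-T}c_2c_3^{-1}=S_1-S_3,\\
c_2^{-1}M^{-1}c_2^{-T}&=c_3^{-1}c_1c_2^{-T}=R_2-R_3,\\
c_2^{-1}M^{-1}c_1^{-1}&=c_3^{-1}.
\end{aligned}$$
Therefore
$$\begin{aligned}
W^TM^{-1}W={}&Y^T(R_1+S_2)Y-2Y^Tc_1^{-1}X-2Z^Tc_2^{-1}Y\\
&+X^T(S_1-S_3)X+2Z^Tc_3^{-1}X+Z^T(R_2-R_3)Z.
\end{aligned}$$
This is the left side of the claimed identity. ∎

### Proof of Theorem 2

*The set $B$ is product-free.* Suppose that $g_1g_2=g_3$ with all $g_i\in B$. Let $e=(1,0,0)^T$, and put $X=xe$, $Y=ye$, $Z=ze$ in Lemma 8. By (B1), the left side becomes the form $\Phi$ of Lemma 4. Hence $\Phi$ is non-degenerate and, by (5),
$$\chi(\det\Phi)=-\chi(\det c_1\det c_2\det c_3).$$

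On the right side, $W=L\,(x,y,z)^T$ for some $3\times3$ matrix $L$ over $K$. So $\det\Phi=(\det L)^2/\det M$. This is non-zero, so
$$\chi(\det\Phi)=\chi(\det M)=\chi(\det c_1\det c_2\det c_3),$$
a contradiction.

*Size.* Choosing rows in turn shows that the number of invertible matrices $U=c^{-1}$ with $U_{11}\ne0$ is
$$(r-1)r^2\,(r^3-r)(r^3-r^2).$$
Multiplying the second row of $U$ by a fixed non-square preserves $U_{11}$ and changes the sign of $\chi(\det U)$. So exactly half of these matrices satisfy (B2).

There are then $(r-1)/2$ choices of $t$. Each determines $S_{11}$ and $R_{11}$, and leaves $r^5$ choices for each of $S$ and $R$. Hence
$$|B|=\tfrac14\,r^{15}(r-1)^3(r^2-1).$$

*Symmetry.* The triples attached to $g^{-1}$ and $-g$ are $(-R,-c^T,-S)$ and $(S,-c,R)$ respectively. Both operations preserve $(c^{-1})_{11}\det c$, and hence preserve (B2). In (B1) they replace $t$ by $t^{-1}$ and by $-t$ respectively. So $B=B^{-1}$, and $B=-B$ when $r\equiv1\pmod4$. In the latter case we pass to $\mathrm{PSp}_6(r)$ as in §3.3.

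*Density.* Since $|\mathrm{Sp}_6(r)|=r^9(r^2-1)(r^4-1)(r^6-1)$, the density of $B$ is
$$\frac{r^6(r-1)^3}{4(r^4-1)(r^6-1)}>\frac{(1-1/r)^3}{4r}\ge\frac2{27r}.$$
Theorem G and (2) give the matching upper bound $\beta(G)\le\big(2/(r^3-1)\big)^{1/3}$. ∎

## 5. Proof of Corollary 3

By §3.4 and §4, each group $G$ in question contains a symmetric product-free set of density at least $2/(27r)$. By (2), $r^3\le2\delta(G)+1\le3\delta(G)$. So this density is at least
$$\frac{2}{27\cdot3^{1/3}}\,\delta(G)^{-1/3}>\frac1{20}\,\delta(G)^{-1/3}.$$
The upper bound is Theorem G.

Finally, if $x,y,z$ lie in a symmetric set and $xyz=1$, then $xy=z^{-1}$ also lies in that set. This is impossible when the set is product-free. ∎

## 6. What remains open

For the groups in Theorems 1 and 2, the proofs give
$$\big(\tfrac14-o(1)\big)\,r^{-1}\le\beta(G)\le\big(2^{1/3}+o(1)\big)\,r^{-1}\qquad(r\to\infty).$$
The best constant is not determined here.

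The construction says nothing about $\mathrm{SL}_2(q)$ when $q$ is even or is not a cube. It does not descend to $\mathrm{PSL}_2(q)$ when $q\equiv3\pmod4$. In particular, the gap in (1) remains for prime $q$, a case proposed as a model problem by Green [5]. Theorem 1 shows that any improvement of the exponent $8/9$ for primes must use a property of $\mathbb F_p$ that fails for $\mathbb F_{r^3}$.
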